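\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\theenumi}{\alph{enumi}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\K}{\mathbb K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fn}{\mathfrak n}
\newcommand{\Nm}{\mathrm N}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\title{The parity problem for ternary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F\in\Z[x,y,z]$ be an absolutely irreducible cubic form with no fixed prime divisor. We show that $F$ is prime at more than $N^{5/2}$ points of size $N$, and that, for each $k\ge3$, it is a product of exactly $k$ distinct primes at $N^{3-o(1)}$ such points. For large $X$, at least $X^{7/10}$ primes up to $X$ are sums of three positive cubes.
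\end{abstract}

\section{Introduction}

Let $F\in\Z[x,y,z]$ be an absolutely irreducible cubic form with no fixed prime divisor. One expects that
\begin{equation}\label{HL}
\#\{v\in\Z^3\cap[1,N]^3:\ |F(v)|\text{ is prime}\}\sim c_F\frac{N^3}{\log N},\qquad c_F>0.
\end{equation}
For $F=x^3+y^3+z^3$ this is in essence Conjecture N of Hardy and Littlewood \cite{HL}. One also expects, after Chowla \cite{Ch}, that $\mu(F(v))$ takes its two signs equally often.

Both conjectures are open, and the parity problem keeps a sieve from giving any lower bound in (\ref{HL}). Heath-Brown \cite{HB} obtained the bound $\gg N^2/\log N$ for three cubes by restricting to the plane $y=z$. His work with Moroz \cite{HBM} gives the same for general $F$. As far as we know, the exponent $2$ has not been improved.

We raise it to $5/2$, and slightly beyond. For products of exactly $k\ge3$ distinct primes we reach the true exponent, $3$. In particular, each sign of $\mu(F(v))$ occurs $N^{3-o(1)}$ times. We also show that at least $X^{7/10}$ primes up to $X$ are sums of three positive cubes, where \cite{HB} gives $\gg X^{2/3}/\log X$. The precise statements are in \S\ref{concl}.

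These results are unconditional. One of their inputs is recent, namely the zero-free half-plane for Dirichlet $L$-functions proved in the preprint \cite{Op}. It enters only in Lemma \ref{fields}.

\subsection{Background}
Friedlander and Iwaniec \cite{FI} overcame the parity problem for $x^2+y^4$ by means of a bilinear estimate. Heath-Brown and Moroz found such an estimate for irreducible binary cubic forms, and Helfgott \cite{He} used it to prove Chowla's conjecture for them. Maynard \cite{Ma} treated incomplete norm forms of higher degree, and Li \cite{Li} treated $x^3+2y^3$ with $y$ smaller than $x$ by a power. In all these works the polynomial is fixed.

A binary cubic form of discriminant $D$ takes about $X^{2/3}|D|^{-1/6}$ values up to $X$. When $D$ is a power of $X$, we are thus below the density $X^{2/3}$ reached in \cite{HB} and \cite{He}. We prove a bilinear estimate that is uniform in the form and has a non-empty range whenever the number of values exceeds $X^{1/2+\epsilon}$. We then apply it to the restrictions of $F$ to a great many planes through the origin.

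The sieve is Harman's \cite{Ha}, phrased in terms of factorization types much as in \cite{FM}. A zero-density theorem replaces the Riemann hypothesis for most fields in our family, an idea found in \cite{KM}.

\subsection{Passing to sublattices}
Once an ideal class is fixed, a bilinear sum for a cubic form has the shape
\[\sum_{\alpha\cdot\beta=0}a_\alpha b_\beta ,\]
where $\alpha$ and $\beta$ are primitive vectors in dual lattices of rank $3$. Heath-Brown applies Cauchy's inequality in $\alpha$ and then writes $\alpha=(\beta_1\wedge\beta_2)/j$. If each $\alpha$ is orthogonal to about $J$ of the vectors $\beta$, then $j$ is of size $J$, and one must understand $b_\beta$ to all moduli of that size.

We first sort the vectors $\beta$ by their image in $\mathbb P^2(\Z/q\Z)$, with $q$ a little smaller than $J$. A given $\alpha$ meets only about $q$ classes, so the diagonal remains small. Inside a class, $\beta_1\wedge\beta_2$ is always divisible by $q$, and only the tiny modulus $j/q$ is left.

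We now need $b_\beta$ to cancel in most classes for a single $q$ of our choice. We take $q$ to be a product of small primes and bring them in one at a time. Each step is an orthogonality argument valid for arbitrary coefficients. The arithmetic of the form is needed only to get cancellation in the original lattice.

\section{Notation}

\subsection{Shorthand}
Throughout, $X$ is large. We write $A\lesssim B$ if $A\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. The letter $\delta$ stands for a positive constant, not always the same. An integer is \emph{$z$-rough} if it has no prime factor below $z$, and $\rho(n,z)$ is the indicator function of this property. Buchstab's function is $\omega$ and Euler's constant is $\gamma_0$, so that $\omega(u)=e^{-\gamma_0}+O(e^{-u})$.

\subsection{Ideals}
Let $f=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3$ be irreducible, with no fixed prime divisor. Let $D$ be its discriminant and $Q=|D|^{1/2}$. Let $f(\theta,1)=0$ and $K=\mathbb Q(\theta)$. The order $R$ with basis $1,\ a_0\theta,\ a_0\theta^2+a_1\theta$ has discriminant $D$ and index form $f$ \cite{DF}. Since $f$ represents a unit modulo every prime, $R$ is locally monogenic. Hence its dual $R^\vee$ under the trace is invertible, and its conductor $\mathfrak f$ satisfies $|d_K|\Nm\mathfrak f=|D|$.

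Put $\partial=f_x(\theta,1)$. By Euler's formula, $R^\vee$ has the basis $1/\partial$, $\theta/\partial$, $a_0\theta^2/\partial$, with traces $0,0,1$. Thus
\[V=\{\xi\in R^\vee:\Tr\xi=0\}=\{(x-\theta y)/\partial:\ x,y\in\Z\}.\]
For non-zero $\xi\in R^\vee$, let $\fn(\xi)=\xi(R^\vee)^{-1}$. This is an integral ideal of norm $n(\xi)=|D\,\Nm\xi|$. On $V$ we have $n(\xi)=|f(x,y)|$.

Ideals of $R$ prime to $D$ are identified with ideals of the maximal order. They obey the usual divisor bounds, uniformly in $f$. We call an ideal \emph{plain} if its norm is square-free and prime to $D$. For plain $\fa$, the lattice $V_\fa=V\cap\fa R^\vee$ has index $\Nm\fa$ in $V$, since $f$ has no fixed prime divisor.

\subsection{Lattices}
Let $\K=K\otimes\R$, and let $|\xi|$ be the largest absolute value of $\xi$ under the three embeddings. The plane lattice $V$ has covolume $\asymp1/Q$, and its non-zero vectors have length at least $Q^{-2/3}$. Therefore
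\begin{equation}\label{count}
\#\{\xi\in V:\ 0<|\xi|\le T\}\ll QT^2+Q^{2/3}T .
\end{equation}
In particular, for $T\ge1$ there are $O(QT^2)$ elements of $R^\vee$ with $|\xi|\le T$ and any given trace.

An \emph{ideal lattice} is a set $\Gamma=t\mathfrak c\subset\K$, with $t\in\K^\times$ and $\mathfrak c$ an invertible fractional ideal of $R$. Its norm is $\Nm\Gamma=|\Nm t|\Nm\mathfrak c$, its covolume is $\asymp Q\Nm\Gamma$, and its dual is $\Gamma^*=\Gamma^{-1}R^\vee$. We define $\beta_1\wedge\beta_2$ by
\[\Tr\big((\beta_1\wedge\beta_2)\beta\big)=\det(\beta_1,\beta_2,\beta),\]
the determinant being taken in a basis of $\Gamma$. If $\beta_1,\beta_2\in\Gamma$, then $\beta_1\wedge\beta_2\in\Gamma^*$.

Fix a Haar measure $d^\times t$ on $\{|\Nm t|=1\}$, depending only on the signature of $K$, and carry it by scaling to the other level sets of the norm. It induces a measure $d\Gamma$ on the ideal lattices of any given norm. The total mass is $\lesssim Q$, by the class number formula for orders. The pairs $(\Gamma,\beta)$ with $0\ne\beta\in\Gamma$ correspond to the pairs $(\fb,\beta)$ with $\fb=\beta\Gamma^{-1}$ integral and invertible. Hence
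\begin{equation}\label{unfold}
\int_{\Nm\Gamma=1/B}\ \sum_{0\ne\beta\in\Gamma}\Psi(\beta,\beta\Gamma^{-1})\,d\Gamma
=\sum_\fb\int_{|\Nm\beta|=\Nm\fb/B}\Psi(\beta,\fb)\,d^\times\beta .
\end{equation}

\subsection{Types}
Fix a small $\nu>0$ and put $z=X^\nu$. The \emph{type} of a square-free integer $p_1\cdots p_k$, with $p_1<\dots<p_k$, is $(t_1,\dots,t_k)$, where $t_i=\log p_i/\log X$.

A function $h$ is \emph{regular} if it is supported on square-free $\sqrt z$-rough integers in $(1,X^2]$ and, as a function of the type, is a finite sum of Lipschitz functions restricted to polytopes. These data must not depend on $X$. We put $h(\fa)=h(\Nm\fa)$ for plain $\fa$, and $h(\fa)=0$ otherwise. Define
\[d_h(t)=\sum_k\int_{\substack{t_1<\dots<t_k\\ t_1+\dots+t_k=t}}h\,\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k},\qquad\langle h\rangle=d_h(1).\]
Thus $\langle h\rangle=1$ for the indicator function of the primes. A \emph{step function} is a regular function that is supported on $z$-rough integers and is piecewise constant, with no face of a polytope lying in the hyperplane $\sum t_i=1$.

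\section{Postulates}

Fix $0<c\le1/8$, $0<\epsilon\le1/100$ and $C\ge1$. We take $\nu$ small in terms of $\epsilon$, and put $\varkappa=e^{-\epsilon/(10\nu)}$. Implied constants and $\delta$ may depend on $c,\epsilon,C,\nu$ and on the regular functions at hand, but never on $f$. The constants in error terms that contain $\varkappa$ are absolute.

Call $K$ \emph{zero-free} if $L(s,\chi)\ne0$ for $\Re s>1-c$, $|\Im s|\le X^3$, and every unitary Hecke character $\chi$ of $K$ of analytic conductor at most $X^3$. In this section and the next we assume that $K$ is zero-free and that $|D|\le X^{1-12\epsilon}$. Put
\[Z=(X/|D|)^{1/3},\qquad Y=QZ^2=X^{2/3}|D|^{-1/6}\ge X^{1/2+2\epsilon}.\]

Let $W:\K\to[0,1]$ be $C$-Lipschitz and supported where all three absolute values lie in $[1/C,C]$. Assume that its integral over the plane $\Tr=0$ is at least $1/C$. Our sequence consists of the values $n(\xi)\asymp X$, $\xi\in V$, with the weights $w(\xi)=W(\xi/Z)$. Let $\mathcal X\asymp Y$ be the integral of $w$ over the plane, divided by the covolume of $V$.

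Let $g(d)$ be the proportion of pairs $(x,y)$ modulo $d$ with $d\mid f(x,y)$, and let $G(z)=\prod_{p<z}(1-g(p))$. Since $g(p)\le\min(3/p,7/9)$, we have $G(z)\gg(\log X)^{-3}$.

By the explicit formula, $\sum_{\Nm\mathfrak p\le x}\log\Nm\mathfrak p=x+O(x^{1-c}\log^2X)$ for $x\le X^2$. It follows that $G(\sqrt z)\sim2G(z)$, and that, for regular $h$ and $x\le X^2$,
\begin{equation}\label{pnt}
\sum_{\Nm\fa\le x}h(\fa)=\frac1{\log X}\int_1^xd_h\Big(\frac{\log u}{\log X}\Big)du+O(xX^{-\delta}).
\end{equation}

\subsection{Statements}
The sieve will use four further properties.
\begin{enumerate}
\item\label{Pa} Let $z_1\in\{\sqrt z,z\}$. For plain $\fa$ whose norm is $z$-rough and at most $YX^{-\epsilon}$,
\[\sum_{\xi\in V_\fa}w(\xi)\rho(n(\xi),z_1)=(1+O(\varkappa))\frac{\mathcal XG(z_1)}{\Nm\fa}+r_\fa,\qquad\sum_\fa|r_\fa|\ll YX^{-\delta}.\]
\item\label{Pb} For any set $\mathcal E$ of plain ideals of norm at most $YX^{-\epsilon}$,
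\[\sum_{\fa\in\mathcal E}\sum_{\xi\in V_\fa}w(\xi)\lesssim Y\sum_{\fa\in\mathcal E}\frac1{\Nm\fa}+YX^{-\epsilon/2}.\]
\item\label{Pc} The $\xi\in V$ such that $n(\xi)$ is $\sqrt z$-rough and $\fn(\xi)$ is not plain have total weight $O(YX^{-\delta})$.
\item\label{Pd} Let $X^{1+\epsilon}/Y\le B\le YX^{-\epsilon}/2$. Let $a$ be bounded and supported on plain ideals. Let $b$ be regular, with $d_b=0$ identically. Suppose that either
\begin{itemize}
\item[(i)] $B\ge|D|X^{-c/20}$, or
\item[(ii)] every integer in the support of $b$ has a prime factor at most $B/Q$.
\end{itemize}
Then
\[\sum_{\xi\in V}w(\xi)\sum_{\substack{\fa\fb=\fn(\xi)\\B\le\Nm\fb<2B}}a(\fa)b(\fb)\ll YX^{-\delta}.\]
\end{enumerate}
The first three are linear. In (\ref{Pd}), either factor may be almost as large as $Y$, the number of terms in the sequence.

\subsection{Verification}

\subsubsection{Linear postulates.}
Let $\fa$ be plain, with $\Nm\fa\le YX^{-\epsilon}$, and let $\lambda_1\le\lambda_2$ be the successive minima of $V_\fa$. Then $\lambda_1\lambda_2\asymp\Nm\fa/Q\le Z^2X^{-\epsilon}$. Call $\fa$ \emph{skew} if $\lambda_2>ZX^{-\epsilon/4}$.

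For skew $\fa$ we have $\lambda_1\ll ZX^{-3\epsilon/4}$, and both $Y/\Nm\fa$ and $\sum_{V_\fa}w$ are $O(ZX^{\epsilon/4}/\lambda_1)$. A shortest vector $\xi$ determines $\fa$ up to $\lesssim1$ choices, as $\fa\mid\fn(\xi)$. By (\ref{count}), the sum of either quantity over all skew $\fa$ is
\[\lesssim ZX^{\epsilon/4}\big(QZX^{-3\epsilon/4}+Q^{2/3}\big)=YX^{-\epsilon/2}+X^{1/3+\epsilon/4}\ll YX^{-\epsilon/2}.\]

If $\fa$ is not skew and $d\le X^{\epsilon/10}$ is prime to $\Nm\fa$, we compare the sum over each coset of $dV_\fa$ with an integral, and get
\[\sum_{\xi\in V_\fa,\ d\mid n(\xi)}w(\xi)=\frac{g(d)\mathcal X}{\Nm\fa}+O\Big(\frac{dX^{-\epsilon/4}Y}{\Nm\fa}\Big).\]
The case $d=1$ gives (\ref{Pb}). The fundamental lemma of the sieve \cite[Ch.~6]{IK}, with level $X^{\epsilon/10}$, gives (\ref{Pa}).

As for (\ref{Pc}), there are $O(1)$ primes $p\ge\sqrt z$ dividing $D$, and each contributes $O(Y/p+X^{1/3})$. If $p\nmid D$, the $\xi$ with $p^2\mid n(\xi)$ make up at most four lattices of index $p^2$, each with $\lambda_1\ge(p^2/|D|)^{1/3}$. They contribute $O(Y/p^2+X^{1/3}p^{-2/3})$. Summing over $\sqrt z\le p\ll X^{1/2}$, we get $O(Y/\sqrt z+X^{1/2})$ in all.

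\subsubsection{Cancellation in ideal lattices.}
For $r\ge1$, consider the pairs $(\Gamma,\gamma)$, where $\Gamma$ is an ideal lattice and $\gamma$ generates the $R$-module $\Gamma/r\Gamma$. They form a quotient of the id\`ele class group of $K$. Its characters are Hecke characters of conductor dividing $r\mathfrak f$, so their $L$-functions have conductor at most $r^3Q^2$.

We use only the unitary characters that are trivial on the positive scalars. These form the dual of the compact group of pairs of norm $1$. Let $\mathcal C(r,T)$ be the set of those whose restriction to $\K^\times$ has frequency at most $T$.

Let $b$ be finitely supported on ideals prime to $rD$, and let $\phi$ be a function on $\K$. For $\Nm\Gamma=1/B$, put
\[\Sigma(\Gamma,\gamma)=\sum_{\beta\in\Gamma,\ \beta\equiv\gamma\,(r\Gamma)}b(\beta\Gamma^{-1})\phi(\beta).\]
By (\ref{unfold}), the Fourier coefficients of $\Sigma$ are
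\begin{equation}\label{four}
\widehat\Sigma(\chi)=\sum_\fb b(\fb)\chi(\fb)\phi_\chi\Big(\frac{\Nm\fb}B\Big),\qquad
\phi_\chi(x)=\int_{|\Nm\beta|=x}\phi\,\overline\chi\,d^\times\beta .
\end{equation}
The pairs of given norm have total mass $\lesssim r^3Q$. By Cauchy and Parseval,
\begin{equation}\label{pars}
\Big(\int\sum_\gamma|\Sigma|\,d\Gamma\Big)^2\le\sum_\chi|\widehat\Sigma(\chi)|^2\lesssim r^3Q\int\sum_\gamma|\Sigma|^2\,d\Gamma .
\end{equation}

\begin{lem}\label{mean}
Let $1\le r,T,M\le X^{O(1)}$. If $b\lesssim1$ is supported on ideals prime to $rD$ of norm $\asymp M$, then
\begin{equation}\label{mv}
\sum_{\chi\in\mathcal C(r,T)}\Big|\sum_\fb b(\fb)\chi(\fb)\Big|^2\lesssim(rT)^{O(1)}(QM+M^2).
\end{equation}
Moreover, for $|t|\le T$,
\begin{equation}\label{second}
\sum_{1\ne\chi\in\mathcal C(r,T)}|L(\tfrac12+it,\chi)|^2\lesssim(rT)^{O(1)}Q .
\end{equation}
\end{lem}
\begin{proof}
Take $B=M$. Let $0\le\phi\ll T^2$ be homogeneous of degree $0$, with integral $1$ on each level set of the norm, and supported within a small multiple of the angle $1/T$ from the positive scalars. For $\chi\in\mathcal C(r,T)$, the function $\phi_\chi$ is then a constant of modulus at least $1/2$. By (\ref{pars}), it is enough to show that
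\[\int\#\{\beta_1,\beta_2\in\Gamma:\ \beta_1\Gamma^{-1}\text{ is prime to }D\}\,d\Gamma\lesssim M+M^2/Q,\]
where $\beta_1,\beta_2$ are confined to a fixed compact subset of $\K^\times$.

Apply (\ref{unfold}) to $\beta_1$, and put $\fb=\beta_1\Gamma^{-1}$. Let $k$ be the largest integer dividing $\beta_1$ in $\Gamma$. The element $\xi=(\beta_1\wedge\beta_2)\beta_1$ lies in $k^2V$ and in $\fb R^\vee$, and $|\xi|\ll M/Q$. It determines $\beta_2$ modulo $\Z\beta_1/k$, and so leaves $O(k)$ choices for $\beta_2$.

The terms with $\xi=0$ contribute $\lesssim\sum_kk\cdot M/k^3\ll M$. If $\xi\ne0$, there are $\lesssim1$ choices of $\fb\mid\fn(\xi)$. By (\ref{count}), these terms contribute
\[\lesssim\sum_{k\ll M}k\Big(\frac{M^2}{Qk^4}+\frac M{k^2}\Big)\lesssim\frac{M^2}Q+M .\]
This proves (\ref{mv}).

The approximate functional equation \cite[Theorem 5.3]{IK} expresses $L(\frac12+it,\chi)$ by sums of length $\lesssim Q(rT)^{O(1)}$. We separate $\chi$ from the weights by Mellin inversion. We also factor out the part of each ideal that is not prime to $rD$, at the cost of $\prod_{\mathfrak p\mid rD}(1-\Nm\mathfrak p^{-1/2})^{-1}\lesssim1$. Then (\ref{second}) follows from (\ref{mv}).
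\end{proof}

For the rest of this section, $B$ and $b$ are as in (\ref{Pd}), with $b$ restricted to norms in $[B,2B)$. Note that $B\ge X^{1/3}$. We write $b_\beta=b(\beta\Gamma^{-1})$. This vanishes unless $\beta$ is primitive in $\Gamma$. All integrals $d\Gamma$ are over $\Nm\Gamma=1/B$.

Fix a Lipschitz function $u\ge0$ of compact support in $\K^\times$, with integral $1$ on $\{|\Nm\beta|=x\}$ for $1\le x\le2$. Fix also a compact neighbourhood $\Omega\subset\K^\times$ of its support.

\begin{lem}\label{equi}
Let $\phi:\K\to[0,1]$ be $\ell$-Lipschitz, $\ell\ge1$, and supported in $\Omega$. Then
\[\Delta(r,\phi):=\int\sum_{\gamma\in\Gamma/r\Gamma}\Big|\sum_{\beta\equiv\gamma}b_\beta\phi(\beta)\Big|\,d\Gamma\ll r\ell BX^{-\delta}.\]
\end{lem}
\begin{proof}
Let $T=X^\eta$, with $\eta$ small in terms of $c$ and $\nu$. Since $\Delta\lesssim B$, we may assume that $r,\ell\le T$. The support of $b$ is then prime to $r$, so only generators $\gamma$ occur.

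We smooth $\phi$ at the scale $T^{-2}$. We also cut each variable $\log\Nm\mathfrak p_i$ of $b$ by a smooth partition of unity of mesh $T^{-2}$, and freeze $b/\prod\log\Nm\mathfrak p_i$ on each cell. Thus $b$ is replaced by a combination, with bounded coefficients, of $T^{O(1)}$ convolutions of smoothly weighted von Mangoldt functions $\Lambda$, restricted to ideals prime to $rD$. By the prime ideal theorem, the change has $\ell^1$ norm $\lesssim BT^{-2}$. By (\ref{unfold}), the two changes alter $\Delta$ by $\lesssim B/T$.

Now use (\ref{four}) and (\ref{pars}). Characters outside $\mathcal C(r,T^3)$ are negligible, as $\phi$ is smooth. We have $\widehat\Sigma(1)\lesssim B/T$ by (\ref{pnt}) and partial summation, because $d_b=0$. After Mellin inversion of $\phi_\chi$, it remains to prove that
\begin{equation}\label{goal}
\sum_{1\ne\chi\in\mathcal C(r,T^3)}\Big|\prod_iP_i(\chi)\Big|^2\lesssim T^{O(1)}B^2X^{-\delta_0},
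\end{equation}
with $\delta_0>0$ independent of $\eta$. Here
\[P_i(\chi)=\sum_{(\fn,rD)=1}\Lambda(\fn)\chi(\fn)u_i(\Nm\fn/M_i),\qquad\prod_iM_i\asymp B,\]
and the $u_i$ are supported in $[1/2,2]$, with $u_i^{(j)}\ll_jT^{O(j)}$. We call $M_i$ the length of $P_i$.

Since $K$ is zero-free, the Borel--Carath\'eodory and three circles theorems show that $L$, $1/L$ and $L'/L$ are $\lesssim1$ for $\Re s\ge1-c/2$, $|\Im s|\le X^2$. Shifting contours, we get
\begin{equation}\label{sup}
P_i(\chi)\lesssim T^{O(1)}M_i^{1-c/2}.
\end{equation}
The same holds if $\Lambda$ is replaced by $1$ or by a truncation of $\mu$.

In case (ii), one factor has length $M$ with $\sqrt z\ll M\ll B/Q$. Apply (\ref{sup}) to it and (\ref{mv}) to the product of the others, which has length $\gg Q$. This gives (\ref{goal}) with $\delta_0=c\nu/2$.

In case (i), apply Heath-Brown's identity \cite{HBid} to each $\Lambda$, and separate the variables by smooth dyadic partitions and Mellin inversion. We may then suppose that each factor has coefficient $1$, or else has coefficient a truncation of $\mu$ and length $\ll B^{1/10}$.

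If some factor has length $M>B^{2/3}$, its coefficient is $1$. Moving to the line $\Re s=1/2$ and using (\ref{second}), we bound the sum of its square over $\chi$ by $\lesssim T^{O(1)}QM$. We estimate the other factors trivially. This suffices, since $Q/M\le X^{c/40}B^{-1/6}\le X^{-1/20}$.

Otherwise some subproduct has length between $B^{1/3}$ and $B^{2/3}$. Apply (\ref{sup}) to the shorter of it and its complement, gaining $B^{-c/3}\le X^{-c/9}$. Apply (\ref{mv}) to the longer, whose length is $\gg B^{1/2}\ge QX^{-c/40}$. We obtain (\ref{goal}) with $\delta_0=c/20$.
\end{proof}

\subsubsection{Bilinear postulate.}
Put $U=B/Q$, so that $\Gamma$ has covolume $\asymp1/U$. As $X=Q^2Z^3$, the bounds on $B$ give
\[U/Z\ge X^\epsilon,\qquad Z^2/U\ge X^\epsilon .\]
Let $E=X^\eta$, with a new small $\eta>0$. Write $U/(ZE)=P^J$, with $J$ an integer and $X^{\epsilon/100}\le P\le X^{\epsilon/50}$. We will choose $q=q_1\cdots q_J$, where $q_i\in(2^iP,2^{i+1}P]$ is prime. Whatever the choice,
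\begin{equation}\label{sizes}
q\asymp\frac U{ZE},\qquad\frac U{q^2}\gg X^\epsilon,\qquad\frac{QU^2}{q^2}\asymp E^2Y,\qquad\frac{qX}B\asymp\frac YE .
\end{equation}

For $d\mid q$, a \emph{$d$-lattice} of $\Gamma$ is a lattice $\Gamma'=\Z\beta+d\Gamma$ with $\beta$ primitive. There are $O(d^2)$ of them, each has index $d^2$, and every primitive vector lies in exactly one. Call $\Gamma'$ \emph{flat} if its dual has a non-zero vector of length at most $X^{\epsilon/4}$. If $\Gamma'$ is not flat, it has a reduced basis of vectors of length $\ll X^{-\epsilon/4}$. In that basis, $\Gamma'\cap\Omega$ lies in a box with $O(U/d^2)$ points and with all sides $\gg X^{\epsilon/4}$.

Flat lattices contain few of our vectors. Suppose that $\beta\in\Omega$ and that $\Z\beta+d\Gamma$ is flat. Then there is a non-zero $\alpha\in\Gamma^*$ with $|\alpha|\le dX^{\epsilon/4}$ and $d\mid\Tr\alpha\beta$. The element $\xi=\alpha\beta\in R^\vee$ has one of $O(X^{\epsilon/4})$ traces, and so is one of $O(Qd^2X^{3\epsilon/4})$ elements. Also $\beta\Gamma^{-1}$ divides $\fn(\xi)$. Hence, if $b_\beta\ne0$, then $\beta\Gamma^{-1}$ lies in a set $\mathcal E_d$, independent of $\Gamma$, with
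\begin{equation}\label{flat}
\#\mathcal E_d\lesssim Qd^2X^{3\epsilon/4}\ll BX^{-\epsilon/4}.
\end{equation}

Define
\[\Delta_d(r,\phi)=\int\sum_{d\text{-lattices }\Gamma'}\ \sum_{\gamma\in\Gamma/r\Gamma}\Big|\sum_{\beta\in\Gamma',\ \beta\equiv\gamma}b_\beta\phi(\beta)\Big|\,d\Gamma .\]

\begin{lem}\label{sub}
For $\phi$ as in Lemma \ref{equi}, the mean of $\Delta_q(r,\phi)$ over all choices of $q$ is at most $\Delta(r,\phi)+O(r^3BX^{-\epsilon/300})$.
\end{lem}
\begin{proof}
Fix $d=q_1\cdots q_{i-1}$ and let $p=q_i$ vary. It is enough to compare the mean of $\Delta_{dp}$ with $\Delta_d$. By (\ref{flat}) and (\ref{unfold}), the vectors in flat $d$-lattices contribute $\lesssim BX^{-\epsilon/4}$.

Fix $\gamma$ and a $d$-lattice $\Gamma'$ that is not flat. Let $s$ be the corresponding inner sum. The $dp$-lattices in $\Gamma'$ correspond to the $m=p^2+p+1$ points of the projective plane of $\Gamma'/p\Gamma'$, and they split $s$ as $s_1+\dots+s_m$. Now
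\[\sum_j|s_j|-|s|\le\sum_j|s_j-s/m|=\sum_{\beta\in\Gamma',\ \beta\equiv\gamma}b_\beta\phi(\beta)\psi_p(\beta).\]
Here $\psi_p$ is a function on $\Gamma'/p\Gamma'$. On the $j$th class it equals the sign of $s_j-s/m$ minus the mean of these signs, and it vanishes at $0$. Thus $|\psi_p|\le2$, and $\psi_p$ has mean zero.

For $p\ne p'$, the mean of $\psi_p\psi_{p'}$ over the box containing $\Gamma'\cap\Omega$ is $O(P^2X^{-\epsilon/4})$, by the Chinese remainder theorem. By Cauchy's inequality in $\beta$, the mean over $p$ of the last sum is therefore $\lesssim P^{-1/2}U/d^2$. Summing over $\gamma$ and $\Gamma'$ and integrating, we get $\lesssim r^3BP^{-1/2}$.
\end{proof}

Let $\Phi$ be a partition of unity on the support of $u$, made of $E^{O(1)}$ functions that are $O(E^5)$-Lipschitz and have supports of diameter $O(E^{-5})$. Let $\eta$ be small enough. Then $E^3<P$, and by Lemmas \ref{equi} and \ref{sub} we can fix $q$ with
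\begin{equation}\label{goodq}
\sum_{r\le E^3}\sum_{\phi\in\Phi}\Delta_q(r,\phi)\ll BE^{-4}.
\end{equation}

By (\ref{unfold}), the sum in (\ref{Pd}) equals
\[\int\sum_{\substack{\alpha\in\Gamma^*,\ \beta\in\Gamma\\\Tr\alpha\beta=0}}a\big(\alpha(\Gamma^*)^{-1}\big)\,b_\beta\,u(\beta)\,w(\alpha\beta)\,d\Gamma .\]
The $\beta$ in flat $q$-lattices contribute $\lesssim YX^{-\epsilon/4}$, by (\ref{flat}) and postulate (\ref{Pb}). Let $\mathcal S$ be the rest.

Every $\alpha$ that occurs is primitive, and its three absolute values are $\asymp Z$. By (\ref{unfold}) applied to $\Gamma^*$, the integral of the number of such $\alpha$ is $\lesssim X/B$. The primitive $\beta$ orthogonal to a given $\alpha$ lie in at most $\prod(q_i+1)\ll q$ of the $q$-lattices. Cauchy's inequality and (\ref{sizes}) give $|\mathcal S|^2\lesssim(Y/E)\,\mathcal T$, where
\[\mathcal T=\int\sum_{\Gamma'}\ \sum_{\alpha\in\Gamma^*\text{ primitive}}\Big|\sum_{\beta\in\Gamma',\ \Tr\alpha\beta=0}b_\beta u(\beta)w(\alpha\beta)\Big|^2d\Gamma\]
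and $\Gamma'$ runs over the $q$-lattices that are not flat. It remains to prove that $\mathcal T\lesssim Y$.

Expand the square. The terms with $\beta_2=\pm\beta_1$ contribute $\lesssim\sum w(\xi)\ll Y$. In the other terms $\beta_1\wedge\beta_2=qj\alpha$, with $j$ a non-zero integer and $|j|\ll U/(qZ)\asymp E$. We detect the primitivity of $\alpha$ with the M\"obius function. These terms then add up to
\begin{equation}\label{off}
\sum_{0<|j|\ll E}\ \sum_{k\ge1}\mu(k)\int\sum_{\Gamma'}\sum_{\substack{\beta_1,\beta_2\in\Gamma'\\ \beta_1\wedge\beta_2\in qjk\Gamma^*}}b_{\beta_1}b_{\beta_2}\Psi_j(\beta_1,\beta_2)\,d\Gamma,
\end{equation}
where $\Psi_j=u(\beta_1)u(\beta_2)w(\alpha\beta_1)w(\alpha\beta_2)$ with $\alpha=(\beta_1\wedge\beta_2)/(qj)$. The function $\Psi_j$ is $O(E)$-Lipschitz. It vanishes on parallel pairs, since $w(0)=0$.

Suppose first that $k>E$. The element $\xi=\alpha\beta_1$ lies in $kV$, and $0<|\xi|\ll Z$. By (\ref{count}) there are $O(Y/k^2+X^{1/3}/k)$ such $\xi$, and there are none if $k>X$. Each leaves $\lesssim1$ choices for the ideal $\beta_1\Gamma^{-1}$. Given $j$, $\Gamma$, $\beta_1$ and $\xi$, the vector $\beta_2$ is determined modulo $\Z\beta_1$, so it has $O(1)$ possible values. By (\ref{unfold}), the terms with $k>E$ contribute $\lesssim E(Y/E+X^{1/3})\ll Y$.

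Now let $k\le E$ and $r=|j|k$. Since $r$ is prime to $q$, and $q$ divides $\beta_1\wedge\beta_2$ throughout $\Gamma'$, the condition in (\ref{off}) depends only on the classes of $\beta_1$ and $\beta_2$ modulo $r\Gamma$. Insert the partition $\Phi$ in both variables and replace $\Psi_j$ by a constant on each piece. This changes $\Psi_j$ by $O(E^{-4})$. By (\ref{sizes}), the error for each pair $(j,k)$ is
\[\lesssim E^{-4}\,Q\,q^2(U/q^2)^2\asymp YE^{-2}.\]
What is left is at most
\[\int\sum_{\Gamma'}\Big(\sum_{\phi\in\Phi}\sum_{\gamma\in\Gamma/r\Gamma}\Big|\sum_{\beta\in\Gamma',\ \beta\equiv\gamma}b_\beta\phi(\beta)\Big|\Big)^2d\Gamma
\ll\frac U{q^2}\sum_{\phi\in\Phi}\Delta_q(r,\phi)\ll YE^{-2},\]
by (\ref{goodq}) and (\ref{sizes}). There are $O(E^2)$ pairs $(j,k)$. Hence $\mathcal T\lesssim Y$ and $\mathcal S\lesssim YE^{-1/2}$. This proves (\ref{Pd}).

\section{Proof}

For regular $h$, put
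\[A(h)=\sum_{\xi\in V}w(\xi)h(\fn(\xi)),\qquad\mathcal M=e^{\gamma_0}\nu\mathcal XG(z)\gg\frac Y{(\log X)^3}.\]
We show that $A(h)$ is close to $\mathcal M\langle h\rangle$ for two kinds of functions $h$. By postulate (\ref{Pc}), values that are not plain may be added or removed at will.

\begin{lem}\label{one}
Let $a$ be the indicator function of $\{1\}$, or a step function supported in $[1,X^{1/2}]$ with $|a|\le1$. Let $h(n)=\rho(n,z)\sum_{m\mid n}a(m)$ for square-free $n$. Then
\[A(h)=\mathcal M\big(\langle h\rangle+O(\varkappa\nu^{-2})+o(1)\big).\]
\end{lem}
\begin{proof}
By (\ref{pnt}), the sums $\sum a(\fa)/\Nm\fa$ and $\sum a(m)/m$ have a common limit $\lambda$, and the corresponding limit for $|a|$ is $O(1/\nu)$. Postulate (\ref{Pa}) gives $A(h)=\mathcal XG(z)(\lambda+O(\varkappa/\nu)+o(1))$. For the indicator function of the $z$-rough integers we have $d(t)=\omega(t/\nu)/\nu$. Hence $\langle h\rangle=e^{-\gamma_0}\nu^{-1}(\lambda+O(\varkappa/\nu))$.
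\end{proof}

\begin{lem}\label{two}
Let $\vartheta>1/2$ satisfy $X^{\vartheta+2\epsilon}\le Y$, and let $h$ be a step function. Suppose that every type with $\sum t_i=1$ in the closure of the support of $h$ has a subsum in $[1/2,\vartheta]$. Suppose also that either $|D|\le X^{1/2+c/40}$, or the subsum can always be chosen to contain a term $t_i\le\epsilon$. Then
\[A(h)=\mathcal M\big(\langle h\rangle+O(\varkappa\langle|h|\rangle)+o(1)\big).\]
\end{lem}
\begin{proof}
Cut $[\nu,2]$ into short intervals. By a \emph{box} we mean the indicator function of the square-free $z$-rough integers whose type has a prescribed number of coordinates in each interval. Near the hyperplane $\sum t_i=1$, the function $h$ lies between two linear combinations $h^\pm$ of boxes that touch the types in the statement. We can make $\langle h^+-h^-\rangle$ as small as we like by shortening the intervals. So it is enough to treat one such box.

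On square-free integers, the box is a positive multiple of $h_1*h_2$, where $h_1$ and $h_2$ are boxes and $h_2$ corresponds to the given subsum. We may assume that $h_2$ is supported in $[X^{1/2-\tau},X^{\vartheta+\tau}]$, and $h_1$ in $[1,X^{1/2+\tau}]$, with $\tau<\min(\epsilon,c/40)$.

Let $m(n)=\rho(n,\sqrt z)-\rho(n,z)$ for square-free $n$. For $1/3\le t\le1$,
\[d_m(t)=\frac2\nu\,\omega\Big(\frac{2t}\nu\Big)-\frac1\nu\,\omega\Big(\frac t\nu\Big)=\frac{1+O(\varkappa)}{e^{\gamma_0}\nu}.\]
Put $\lambda(t)=d_{h_2}(t)/d_m(t)$, which is piecewise Lipschitz, and
\[b(n)=h_2(n)-\lambda(\log n/\log X)\,m(n).\]
Then $b$ is regular and $d_b=0$. Postulate (\ref{Pd}) applies on each dyadic range. Under the first hypothesis we are in case (i). Under the second we are in case (ii), because $B/Q\ge X^{5\epsilon}$. Therefore
\[A(h_1*h_2)=\sum_\fa h_1(\fa)\sum_{\xi\in V_\fa}w(\xi)\,m(n(\xi))\,\lambda\Big(\frac{\log(n(\xi)/\Nm\fa)}{\log X}\Big)+O(YX^{-\delta}).\]
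Here we have used $m(n/\Nm\fa)=m(n)$, which holds because $\Nm\fa$ is $z$-rough.

Replacing $n(\xi)$ by $X$ inside $\lambda$ moves the argument by $O(1/\log X)$. By (\ref{Pa}) and (\ref{pnt}), this costs $o(\mathcal M)$, the jumps of $\lambda$ included. The same two facts then give
\[A(h_1*h_2)=(1+O(\varkappa))\,\mathcal X\big(G(\sqrt z)-G(z)\big)\int d_{h_1}(t)\lambda(1-t)\,dt+o(\mathcal M).\]
Since $G(\sqrt z)\sim2G(z)$ and $\int d_{h_1}(t)d_{h_2}(1-t)\,dt=\langle h_1*h_2\rangle$, we are done.
\end{proof}

\begin{prop}\label{binary}
There is a $\delta_1>0$, depending only on $c$, with the following property. Let $f$ be irreducible with no fixed prime divisor, let $K$ be zero-free, and let $X$ be large.
\begin{itemize}
\item[(i)] If $|D|\le X^{1/2+\delta_1}$, the $\xi\in V$ with $n(\xi)$ prime have total weight $\gg Y(\log X)^{-3}$.
\item[(ii)] Fix $\epsilon_1>0$ and $k\ge3$. If $|D|\le X^{1-\epsilon_1}$, the $\xi\in V$ with $n(\xi)$ a product of exactly $k$ distinct primes have total weight $\gg Y(\log X)^{-3}$.
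\end{itemize}
The implied constants and the threshold for $X$ depend only on $c,C,\epsilon_1,k$.
\end{prop}
\begin{proof}
For (ii), take $\epsilon\le\epsilon_1/30$, $\vartheta=1/2+3\epsilon$ and $\nu<\epsilon/(2k)$. Apply Lemma \ref{two} to the indicator function of the types $(t_1,\dots,t_k)$ with
\[t_1,\dots,t_{k-2}\in[\nu,2\nu],\qquad t_{k-1}\in[\tfrac12-2\epsilon,\tfrac12-\epsilon].\]
The subsum is the one that omits $t_{k-1}$. We have $\langle h\rangle>0$, and $A(h)\ge\mathcal M\langle h\rangle/2$ if $\nu$ is small.

For (i), take $\vartheta$ slightly below $7/12$. Put $\epsilon=(7/12-\vartheta)/3$ and $\delta_1=\min(c/40,\epsilon)$, so that $X^{\vartheta+2\epsilon}\le Y$. Let $y=X^{2\vartheta-1}$ and $x=X^{1-\vartheta}$. Say that a step function is \emph{of type II} if, for $n\asymp X$, it is supported on integers with a divisor in $[x,xy]$. Lemma \ref{two} applies to such functions, since a subsum may be replaced by its complement.

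Let $n\asymp X$ be square-free and $z$-rough. By Buchstab's identity,
\[\rho(n,x)=\rho(n,y)-\sum_{\substack{p\mid n\\y\le p<x}}\rho(n/p,y)+\sum_{\substack{pp'\mid n\\y\le p'<p<x}}\rho(n/pp',p').\]
The left side differs from the indicator function of the primes by a function of type II.

Let $m$ be $1$ or one of the primes $p$ in the first sum. We have $\rho(n/m,y)=\sum_d\mu(d)$, where $d$ runs over the divisors of $n$ composed of primes below $y$. Impose the condition $md<x$. This changes nothing unless $md\ge x$ for some $d$. In that case, multiplying $m$ by the primes of $d$ one at a time, we find a divisor of $n$ in $[x,xy]$.

Hence the indicator function of the primes is $h_{\rm I}+h_{\rm II}+h_+$, where $h_{\rm I}$ is covered by Lemma \ref{one}, $h_{\rm II}$ is of type II, and $h_+\ge0$ is the part of the last sum with $pp'\notin[x,xy]$. As $h_{\rm II}(n)$ is at most a constant times the number of divisors of $n$, we have $\langle|h_{\rm II}|\rangle\ll\nu^{-2}$. Dropping $A(h_+)$, we see that the weight of the primes is at least
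\[\mathcal M\big(1-\langle h_+\rangle+O(\varkappa\nu^{-2})+o(1)\big).\]
Here
\[\langle h_+\rangle=\iint\omega\Big(\frac{1-s-t}t\Big)\frac{ds\,dt}{st^2},\]
taken over $2\vartheta-1\le t<s<1-\vartheta$, $s+2t\le1$, $s+t\notin[1-\vartheta,\vartheta]$. This is continuous in $\vartheta$, so we may estimate it at $\vartheta=7/12$.

The part with $s+t<5/12$ has area $1/576$. There $s,t\ge1/6$, and the argument of $\omega$ exceeds $2$, so that $\omega\le0.6$. This part is at most $0.6\cdot216/576=0.225$.

In the part with $s+t>7/12$, the numbers $s$, $t$ and $t'=1-s-t$ lie in $[1/6,5/12]$, and $t$ is the least of them. The area is $1/96$, and $stt'\ge25/864$. Also $(t'/t)\,\omega(t'/t)\le1+\log(3/2)<1.41$. This part is at most $1.41\cdot864/(25\cdot96)<0.51$.

Thus $\langle h_+\rangle<3/4$ for $\vartheta$ near $7/12$. It remains to take $\nu$ small.
\end{proof}

\section{Conclusion}\label{concl}

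We need two results on zeros. First, no Dirichlet $L$-function vanishes in $\Re s>7/8$ \cite{Op}. Second, for fixed $n$ and $1/2\le\sigma\le1$, the $L$-functions of the normalized cuspidal automorphic representations of $\mathrm{GL}_n/\mathbb Q$ of analytic conductor at most $T$ have, all together, $\ll T^{O_n(1-\sigma)}$ zeros with $\Re s>\sigma$ and $|\Im s|\le T$ \cite[Theorem 1.2]{TZ}.

\begin{lem}\label{fields}
If $c$ is a small enough absolute constant, then all but $O(X^{1/100})$ non-cyclic cubic fields with $|d_K|\le X$ are zero-free.
\end{lem}
\begin{proof}
Let $\chi$ be a unitary Hecke character of $K$. Then $L(s,\chi)$ is the $L$-function of the three-dimensional representation $\Ind\chi$ of the Weil group of $\mathbb Q$. Write $\Ind1=1\oplus\pi_K$. The representation $\pi_K$ is irreducible and dihedral, and it determines $K$.

If $\Ind\chi$ is reducible, it contains a character $\psi$, and so equals $\psi\oplus(\psi\otimes\pi_K)$. The factor $L(s,\psi)$ has no zeros in $\Re s>7/8$. Hence a field that is not zero-free gives an irreducible representation $\pi$, equal to $\Ind\chi$ or to $\psi\otimes\pi_K$, whose $L$-function has a zero with $\Re s>1-c$.

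By \cite[\S14]{JPSS} and \cite[\S12]{JL}, $\pi$ is automorphic and cuspidal. After we normalize it by a twist, its analytic conductor and the height of the zero are $X^{O(1)}$. So there are $\ll X^{O(c)}$ possibilities for $\pi$. In both cases $\pi_K$ occurs in $\pi\otimes\overline\pi$, which has dimension at most $9$. Thus each $\pi$ comes from at most four fields.
\end{proof}

Fix such a $c$, and let $F$ be as in the introduction. For primitive $\mathbf h\in\Z^3$, let $f_{\mathbf h}$ be the restriction of $F$ to the lattice $\mathbf h^\perp\cap\Z^3$. Its discriminant is $F^*(\mathbf h)$, where $F^*$ is a form of degree $6$. A general tangent to the curve $F=0$ is a simple tangent, so $F^*$ vanishes to first order along the dual curve. In particular, $F^*$ is not a constant times a square.

\begin{lem}\label{planes}
Fix a non-empty open set $\mathcal H\subset\R^3$ on whose compact closure $F^*\ne0$. Let $X^{1/40}\le H=o(X^{1/6})$. There are $\gg H^3$ primitive $\mathbf h\in H\mathcal H$ such that $f_{\mathbf h}$ is irreducible, has no fixed prime divisor, and defines a zero-free field.
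\end{lem}
\begin{proof}
If $p\ge3$ and $F$ has no linear factor modulo $p$, then $f_{\mathbf h}\not\equiv0\pmod p$, and $p$ is not a fixed divisor. For each of the finitely many other primes, choose $v_p$ with $p\nmid F(v_p)$ and require that $\mathbf h\cdot v_p\equiv0\pmod p$. This leaves $\gg H^3$ primitive vectors. By Hilbert's irreducibility theorem \cite[Ch.~13]{Se}, only $o(H^3)$ of them give reducible forms.

Let $0<|d|\le X$, and suppose that $dF^*(\mathbf h)$ is a square. By the Lang--Weil estimate, this excludes at least a third of the classes modulo each large prime $p\nmid d$. By the large sieve \cite[Ch.~12]{Se}, there are $O(H^{5/2}\log H)$ such $\mathbf h$, uniformly in $d$.

Taking $d=1$, we remove the cyclic fields. Taking $d=d_K$ for each exceptional field of Lemma \ref{fields}, we remove $O(X^{1/100}H^{5/2}\log H)=o(H^3)$ further vectors.
\end{proof}

\begin{main}
Let $F\in\Z[x,y,z]$ be an absolutely irreducible cubic form with no fixed prime divisor. Let $S\subset\R^3$ be a non-empty open set, and let $N$ be large. Then
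\[\#\{v\in\Z^3\cap NS:\ |F(v)|\text{ is prime}\}\gg_{F,S}N^{5/2+\delta},\]
where $\delta>0$ is absolute. For every $k\ge3$ and $\varepsilon>0$,
\[\#\{v\in\Z^3\cap NS:\ |F(v)|\text{ is a product of $k$ distinct primes}\}\gg_{F,S,k,\varepsilon}N^{3-\varepsilon}.\]
\end{main}
\begin{proof}
Choose $v_0\in S$ with $F(v_0)\ne0$, and a real $\mathbf h_0\perp v_0$ with $F^*(\mathbf h_0)\ne0$. This is possible because only finitely many lines through $v_0$ meet the curve in fewer than three complex points. Let $\mathcal H$ be a small ball about $\mathbf h_0$, and put $X=N^3$. Let $\mathbf h$ be as in Lemma \ref{planes}, and $f=f_{\mathbf h}$. Then $|D|\asymp H^6$ and $Y\asymp N^2/H$.

The lattice $\mathbf h^\perp\cap\Z^3$ is identified with $V$ by a linear map $v\mapsto\xi$. The three embeddings of $|D|^{1/3}\xi$ are linear forms in $v$ with sum $0$ and product $\pm F(v)$. These conditions determine the forms up to their order and a common sixth root of unity. Up to these choices they vary continuously with the plane.

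Hence the map $v/N\mapsto\xi/Z$ and its inverse are bounded uniformly in $\mathbf h$, and all three absolute values of $\xi/Z$ are $\asymp1$ when $v/N$ is near $v_0$. We can therefore choose $W$, with $C$ depending only on $F$ and $S$, so that $w(\xi)\ne0$ only when $v/N$ lies in a small ball about $v_0$ inside $S$.

Whenever Proposition \ref{binary} applies, it gives $\gg N^2H^{-1}(\log N)^{-3}$ points of the required kind on each plane. They are primitive, as $F(v)$ is square-free. Two distinct planes meet in a line whose primitive vectors have length $O(H^2)=o(N)$, so no point is counted twice. In all we obtain $\gg N^2H^2(\log N)^{-3}$ points.

For primes, take $H=N^{1/4+\delta}$ with $\delta=\delta_1/3$. For products of $k$ primes, take $H=N^{1/2-\varepsilon/3}$, with $\varepsilon$ small.
\end{proof}

\begin{cor}
If $F$ is moreover non-singular, then $|F|$ takes $\gg N^{99/47-\varepsilon}$ distinct prime values on $\Z^3\cap NS$. In particular, for large $X$, at least $X^{7/10}$ primes up to $X$ are sums of three positive cubes.
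\end{cor}
\begin{proof}
Take $H=N^{6/47}$ in the last proof, and put $B=NH^{-1/2}=N^{44/47}$. Each plane carries $\gg B^2(\log N)^{-3}$ points at which $|F|$ is prime, and $F$ has the same sign at all of them. We thin out the planes in three steps.

First, only $O(H^{3-2\varepsilon})$ planes contain a non-zero integer vector shorter than $H^{1/2-\varepsilon}$. Discard them. On the others, our points have coordinates $O(BH^\varepsilon)$ in a reduced basis.

Second, discard $\mathbf h$ if $m^6\mid F^*(\mathbf h)$ for some $m>H^\varepsilon$. Necessarily $m\ll H$. The form $F^*$ is now absolutely irreducible. For large $p\ll H$, it thus has $O(p)$ singular zeros modulo $p$, and Hensel's lemma at the other zeros shows that $p^2\mid F^*(\mathbf h)$ for $O(H^3/p^2+H^2)$ vectors. The primes $p>p_0$ therefore account for $O(H^3/p_0)+o(H^3)$ vectors. If all primes of $m$ are at most $p_0$, then $F^*(\mathbf h)$ is divisible by an unboundedly high power of one of them, and this happens for $o(H^3)$ vectors. So we lose $o(H^3)$ planes.

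Third, by Pila's bound for irreducible affine surfaces of degree $6$ \cite{Pi}, the form $F^*$ takes any given value $O(H^{7/6+\varepsilon})$ times. We can thus select $J$ planes, with $H^{11/6-2\varepsilon}\ll J\le H^{11/6}=B^{1/4}$, so that no ratio of two of their discriminants is a rational sixth power.

For two selected planes, with forms $f_1$ and $f_2$, consider the smooth cubic surface $f_1(x_1,y_1)=f_2(x_2,y_2)$. Neither form has a rational zero. A rational line on the surface would therefore be the graph of a matrix $M\in\mathrm{GL}_2(\mathbb Q)$ with $f_1=f_2\circ M$, and the ratio of the discriminants would be $(\det M)^6$. So each of the $27$ lines has at most one rational point.

Salberger \cite{Sa} shows that a cubic surface has $O_\varepsilon(T^{12/7+\varepsilon})$ rational points of height at most $T$ outside its lines, uniformly in the surface. Hence two selected planes carry $O(B^{7/4})$ pairs of points with a common prime value. On a single plane a prime value occurs $\lesssim1$ times, since $\xi$ is then determined up to units and $O(1)$ choices.

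By Cauchy's inequality, the number of distinct primes is
\[\gtrsim\frac{(JB^2)^2}{JB^2+J^2B^{7/4}}\gg JB^2\gg N^{99/47-O(\varepsilon)} .\]
Finally, $99/47>21/10$.
\end{proof}

\section{Final remarks}

Proposition \ref{binary} applies to every binary form whose field is zero-free. Under the Riemann hypothesis for Hecke $L$-functions of cubic fields, or given any common zero-free half-plane for them, it shows that an irreducible binary cubic form with no fixed prime divisor represents a prime $\ll|D|^2$. This is an analogue of Linnik's theorem, with exponent $2$.

We have not proved (\ref{HL}), nor that $\mu(F(v))$ has mean zero. The least plane through the origin and a typical point of size $N$ has $H$ of size about $N^{1/2}$. There $Y$ is about $X^{1/2}$, and the range in postulate (\ref{Pd}) shrinks to a point. Binary quartic forms have the same density.

The exponent $5/2$ has a different source, namely condition (i) of the postulate. We can distribute primes among almost all ideal classes only when their norm is nearly $|D|$ or larger, whereas $|D|^{1/2+\epsilon}$ should suffice. The sieve has room to spare, so any improvement on this point would raise the exponent.

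\end{document}
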